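\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,hyperref}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\numberwithin{equation}{section}
\newcommand{\cx}{\mathbb{C}}
\newcommand{\dbar}{\overline{\partial}}
\newcommand{\eps}{\varepsilon}
\newcommand{\Rr}{\mathsf{R}}
\newcommand{\Mm}{\mathfrak{M}}
\newcommand{\bc}{\mathsf{bc}}
\newcommand{\ce}{\mathsf{ce}}
\newcommand{\Ai}{\mathcal{A}^{-\infty}}
\newcommand{\norm}[1]{\left\Vert#1\right\Vert}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\cl}{cl}
\title[Mappings of domains with generic corners]{Holomorphic mappings and boundary currents of domains with generic corners}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
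\maketitle

\section{Introduction}

\subsection{Boundary Regularity of Holomorphic Mappings}
Fefferman \cite{Fef74} proved in 1974 that a biholomorphism between smoothly bounded strictly pseudoconvex domains extends smoothly to the boundary. Bell and Ligocka \cite{BL80,Bel81} traced this to the global regularity of the Bergman projection, known as Condition~R. Bell and Catlin \cite{BC82} and Diederich and Forn{\ae}ss \cite{DF82} then treated proper maps between smoothly bounded pseudoconvex domains whose source satisfies Condition~R, as it does when it has finite type \cite{Cat87}. Bell \cite{Bel84} removed pseudoconvexity at the price of Condition~R on both domains. That condition can fail, however, even on pseudoconvex domains \cite{Bar84,Chr96}. For real analytic boundaries the reflection principle offers another route, and Diederich and Pinchuk \cite{DP03} showed by it that a proper map which is continuous up to the boundary extends holomorphically. A survey of the subject is given in \cite{PSS17}.

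Among piecewise smooth domains, the natural class for this problem consists of those with \emph{generic corners}. Their mappings were studied by Webster \cite{Web82} and Forstneri\v{c} \cite{For93} by reflection, and by Chakrabarti and Verma \cite{CV13} under the hypotheses of pseudoconvexity and Condition~R. On these domains one can integrate by parts against holomorphic functions of polynomial growth, as Barrett \cite{Bar95} showed. Chakrabarti and Shafikov \cite{CS15} used this to attach a boundary current to every such function. They characterized the resulting currents on smooth domains and on their products, and left the general case open.

In this paper we use the pairing with functions of polynomial growth in place of the Bergman projection. The outcome is that, on all domains with generic corners, discontinuity is the only obstruction to the smooth extension of a biholomorphism, and that this obstruction does occur. We also characterize the boundary currents of all such domains.

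\subsection{Main Results}
We say that a relatively compact domain $\Omega$ in a complex manifold has \emph{generic corners} if near each $p\in\partial\Omega$ it is given by
\begin{equation}\label{eq-corner}
r_1>0,\ \dots,\ r_m>0,\qquad \partial r_1\wedge\dots\wedge\partial r_m\neq0,
\end{equation}
where the $r_j$ are real $\mathcal C^\infty$ functions vanishing at $p$. The hypersurfaces $\{r_j=0\}$ are the \emph{faces} through $p$. This is the local form of the definition in \cite{CS15}. It includes all smoothly bounded domains and their products.

\begin{thm}\label{thm-bihol}
Let $F:\Omega\to\Omega'$ be a biholomorphism between bounded domains in $\cx^n$ with generic corners. If $F$ or $F^{-1}$ extends continuously to the boundary, then $F$ extends to a $\mathcal C^\infty$ diffeomorphism of $\overline\Omega$ onto $\overline{\Omega'}$.
\end{thm}

Nothing is assumed about the Levi forms of the faces or about the Bergman projections. The hypothesis of continuity cannot be omitted:

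\begin{thm}\label{thm-example}
There is a biholomorphism between two bounded pseudoconvex domains in $\cx^2$ with generic corners which has no continuous extension to the boundary.
\end{thm}

Fridman \cite{Fri83} found discontinuous biholomorphisms between piecewise smooth domains. Our example is built from the worm domain of \cite{DF77}, and is related to a construction of Barrett \cite{Bar86}. It needs corners. We do not decide here whether continuity is automatic for arbitrary smooth boundaries.

Together with the Bochner-Hartogs theorem, Theorem~\ref{thm-bihol} gives a regularity theorem for CR maps with no nondegeneracy hypothesis.

\begin{cor}\label{cor-cr}
Let $M,M'$ be compact connected $\mathcal C^\infty$ real hypersurfaces in $\cx^n$, $n\geq2$. A homeomorphism of $M$ onto $M'$ whose components are CR functions is a $\mathcal C^\infty$ diffeomorphism.
\end{cor}

Now let $F:\Omega\to\Omega'$ be a proper holomorphic map. For $p'\in\partial\Omega'$, let $\cl(p')\subset\partial\Omega$ be the set of limits of sequences $z_j\in\Omega$ with $F(z_j)\to p'$. Theorem~\ref{thm-bihol} follows from the next result.

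\begin{thm}\label{thm-proper}
Let $F:\Omega\to\Omega'$ be a proper holomorphic map between bounded domains in $\cx^n$ with generic corners. If $\cl(p')$ is finite for each $p'\in\partial\Omega'$, then $F\in\mathcal C^\infty(\overline\Omega)$.
\end{thm}

The hypothesis can be verified from the geometry of the source alone. Recall that a hypersurface has \emph{finite type} at a point if the normalized orders of contact of complex curves with it at that point are bounded \cite{DA82}.

\begin{thm}\label{thm-finite}
Let $\Omega,\Omega'\subset\cx^n$ be bounded domains with generic corners. Suppose that at each $p\in\partial\Omega$ the faces through $p$ have finite type. Then every proper holomorphic map $\Omega\to\Omega'$ belongs to $\mathcal C^\infty(\overline\Omega)$.
\end{thm}

The proof of Theorem~\ref{thm-proper} starts, as in \cite{Bel81}, from the following observation. If $u$ is the Jacobian of $F$ and $\phi$ is smooth, then $u\cdot(\phi\circ F)$ can be paired with holomorphic functions of polynomial growth. Two further ideas are needed. In Section~\ref{sec-growth} we show that holomorphic maps preserve polynomial growth, which replaces the Hopf lemma in the absence of pseudoconvexity. In Section~\ref{sec-pairing} we show that a \emph{local} substitute for Condition~R holds at every generic corner. Its error terms are suppressed in Section~\ref{sec-smooth} by choosing for $\phi$ a peak function of the set where regularity fails.

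Finally, let $\Ai(\Omega)$ be the space of holomorphic functions on $\Omega$ bounded by a multiple of a negative power of the distance to $\partial\Omega$. For $f\in\Ai(\Omega)$, the \emph{boundary current} $\bc f$ of \cite[Theorem~1.1]{CS15} is the $(0,1)$-current given locally by
\begin{equation}\label{eq-bc}
\langle\bc f,\omega\rangle=\lim_{x\downarrow0}\int_{\partial\Omega}f(\cdot+xv)\,\omega,
\end{equation}
where $v$ points into $\Omega$. The last section answers the question left open in that paper.

\begin{thm}\label{thm-currents}
Let $\Omega$ be a domain with generic corners, as in \cite{CS15}, in a connected complex manifold $\Mm$ of dimension $n$, with $\partial\Omega\ne\emptyset$. A $(0,1)$-current $\gamma$ is the boundary current of some $f\in\Ai(\Omega)$ if and only if it annihilates every test form $\omega$ of bidegree $(n,n-1)$ such that either
\begin{enumerate}
\item[(a)] $\dbar\omega=0$ on $\overline\Omega$, or
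\item[(b)] the pullback of $\omega$ to the smooth part of $\partial\Omega$ vanishes.
\end{enumerate}
\end{thm}

A sum of distributions carried by the faces of $\Omega$ annihilates the forms in (b). Thus the third condition (canonicality) in \cite[Theorem~1.4]{CS15} follows from the other two.

\section{Polynomial growth and holomorphic maps}\label{sec-growth}

\subsection{Notation}
Until Section~\ref{sec-currents}, $\Omega$ and $\Omega'$ are bounded domains in $\cx^n$ with generic corners. They are Lipschitz domains. For an open set $D$ let $d_D=\dist(\cdot,\partial D)$, and put $\delta=d_\Omega$, $\delta'=d_{\Omega'}$. We write $\norm{\cdot}_E$ for the norm of $L^2(E)$, and
\[
\partial_v=\sum v_i\frac{\partial}{\partial z_i},\qquad |\Phi|_k=\sum_{|\beta|\le k}\Big|\frac{\partial^\beta\Phi}{\partial z^\beta}\Big|.
\]
Note that $|\Phi|_k$ involves \emph{no derivatives in $\overline z$}.

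A proper holomorphic map $F:\Omega\to\Omega'$ is a branched covering. We denote its number of sheets by $\nu$, count preimages with multiplicity, and put $u=\det F'$. Symmetric polynomials in the points of $F^{-1}(y)$ are bounded holomorphic functions of $y$. We also use the following elementary fact. Given $x_1,\dots,x_\nu\in\cx^n$, there is a linear form $\ell$ of norm one with
\begin{equation}\label{eq-linear}
|\ell(x_i)|\ge c|x_i|\quad\text{for all }i,\qquad c=c(n,\nu)>0.
\end{equation}

\subsection{The radius of growth}
Let $D\subset\cx^n$ be open and bounded, let $s\geq1$, and let $g\in\mathcal O(D)$ satisfy $|g|\le d_D^{-s}$. For $z\in D$, let $\Rr(z)$ be the largest $r\le1$ such that
\[
|\partial_v^jg(z)|\le j!\,r^{-j-s}\qquad\text{for all } j\ge0 \text{ and all unit vectors } v.
\]
The Cauchy estimates give $\Rr\ge\min(1,d_D/2)$. Moreover, if the segment $[z,z_1]$ lies in $D$, then
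\begin{equation}\label{eq-shift}
\Rr(z)\ge r,\quad |z_1-z|\le r/4\quad\Longrightarrow\quad\Rr(z_1)\ge r/4.
\end{equation}
Indeed, the Taylor series at $z$ is bounded by $4r^{-s}$ on $B(z,3r/4)$ and represents $g$ near $z_1$, and we may apply the Cauchy estimates on $B(z_1,r/2)$. We treat a bounded function by multiplying it by a constant and taking $s=1$.

An \emph{$a$-direction} for a set $E\subset D$ is a unit vector $v$ such that $z+xv\in D$ and $d_D(z+xv)\ge ax$ whenever $z\in E$ and $0<x\le a$. The next result is a quantitative form of Hartogs' lemma, in the spirit of the propagation theorem of Hanges and Treves \cite{HT83}.

\begin{prop}\label{prop-hopf}
Let $X\subset\cx^n$ be open, let $\pi$ be a proper holomorphic map of $X$ onto a bounded Lipschitz domain $Y\subset\cx^n$, and let $\Phi:X\to D$ be holomorphic. Suppose there is $0<a\le1/2$ such that, for every $y\in Y$, the set $\Phi(\pi^{-1}(B(y,a\,d_Y(y))))$ has an $a$-direction. Then there are $c>0$ and an integer $N\geq1$, independent of $g$ and $s$, such that
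\[
\Rr(\Phi(x))\ge c\,d_Y(\pi(x))^N,\qquad x\in X.
\]
\end{prop}

\begin{proof}
Fix $y\in Y$. For $0<\theta\le1$ let $E_\theta(y)=\Phi(\pi^{-1}(B(y,\theta a\,d_Y(y))))$. We claim that
\begin{equation}\label{eq-step}
\Rr\ge r\ \text{ on }E_{1/4}(y)\quad\Longrightarrow\quad \Rr\ge ar/128\ \text{ on }E_{1/2}(y).
\end{equation}
Let $v$ be an $a$-direction for $E_1(y)$ and let $t=ar/128$. Then $\Rr(z+tv)\ge at/2$ for $z\in E_1(y)$. By \eqref{eq-shift}, $\Rr(z+tv)\ge r/4$ for $z\in E_{1/4}(y)$. For each $j$ and each unit vector $e$, the function
\[
y_1\mapsto\max_{\pi(x)=y_1}\log|\partial_e^jg(\Phi(x)+tv)|
\]
is plurisubharmonic on $B(y,a\,d_Y(y))$. The three circles theorem therefore gives
\[
\Rr(z+tv)\ge\Big(\frac{at}{2}\cdot\frac r4\Big)^{1/2}=4t,\qquad z\in E_{1/2}(y).
\]
Using \eqref{eq-shift} to move back from $z+tv$ to $z$, we obtain \eqref{eq-step}.

Fix $y_0\in Y$. The set $E_{1/4}(y_0)$ is relatively compact in $D$, so $\Rr\geq c$ on it. Since $Y$ is Lipschitz, any $y\in Y$ is the endpoint of a chain $y_0,\dots,y_J=y$ with $|y_{i+1}-y_i|\le a\,d_Y(y_i)/8$ and $J\le C+C\log^+(1/d_Y(y))$. Then $E_{1/4}(y_{i+1})\subset E_{1/2}(y_i)$, and we apply \eqref{eq-step} $J$ times.
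\end{proof}

\begin{cor}\label{cor-pullback}
If $\Phi:Y\to D$ is a holomorphic map between bounded Lipschitz domains in $\cx^n$, then $\Rr(\Phi(y))\ge c\,d_Y(y)^N$, with $c,N$ independent of $g$ and $s$. In particular, composition with $\Phi$ maps $\Ai(D)$ into $\Ai(Y)$.
\end{cor}

\begin{proof}
There is $a_0>0$ such that every subset of $D$ of diameter at most $a_0$ has an $a_0$-direction. By the Cauchy estimates, $\Phi(B(y,a\,d_Y(y)))$ has diameter at most $Ca$. So the proposition applies with $\pi$ the identity and $a$ small.
\end{proof}

\subsection{The Jacobian of a proper map}

\begin{prop}\label{prop-jacobian}
If $F:\Omega\to\Omega'$ is proper, there are $c,N_1>0$ such that
\[
\int_{B(z,\delta(z)/2)}|u|^2\ge c\,\delta(z)^{N_1},\qquad z\in\Omega.
\]
\end{prop}

\begin{proof}
For a linear form $\ell$ of norm one, let $g(y)=\prod_{F(x)=y}\ell(x-z)$. These functions are uniformly bounded on $\Omega'$ and vanish at $F(z)$. By Corollary~\ref{cor-pullback}, their radius of growth at $F(z)$ is at least $r=c\,\delta(z)^N$.

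Let $\Gamma\subset\Omega'$ be a cone of fixed aperture with vertex $F(z)$ and small length $\lambda\le r/4$. By \eqref{eq-shift}, $|g|\le C\lambda r^{-2}$ on $\Gamma$. By \eqref{eq-linear}, each $y\in\Gamma$ therefore has a preimage $x$ with $|x-z|^\nu\le C\lambda r^{-2}$. Take $\lambda=c_1r^2\delta(z)^\nu$ with $c_1$ small. Then $F(B(z,\delta(z)/2))$ contains $\Gamma$, whose volume is a constant multiple of $\lambda^{2n}$.
\end{proof}

\section{Integration by parts at a generic corner}\label{sec-pairing}

\subsection{Bell's estimate}
Fix $p\in\partial\Omega$, let $r_1,\dots,r_m$ be as in \eqref{eq-corner}, and write $\Omega(r)=\Omega\cap B(p,r)$. Because the corner is generic, there are smooth $(1,0)$ vector fields $L_1,\dots,L_m$ near $p$ with $L_jr_i=\delta_{ij}$.

The following estimate is due to Bell \cite{Bel81} for smooth boundaries. It is a variant of the formula used in \cite{Bar95,CS15} to extend functions of polynomial growth across a corner.

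\begin{lem}\label{lem-bell}
Let $U$ be a small neighborhood of $p$ and let $K\subset U$ be compact. Let $g\in\mathcal O(\Omega\cap U)$, let $\Phi\in\mathcal C^\infty(\Omega\cap U)$ vanish outside $K$, and suppose that $\Phi\overline g$ is integrable. Then, for $k\geq1$,
\[
\Big|\int_{\Omega\cap U}\Phi\,\overline g\Big|\le C_k\int_{\Omega\cap U}\delta^k\,|\Phi|_k\,|g|.
\]
\end{lem}

\begin{proof}
Let $V=\sum L_j$ and $\rho=\min_jr_j$. Then $\rho$ is Lipschitz and $\rho\le C\delta$ on $\Omega\cap K$. Also $V\overline g=0$, and $V\rho=1$ almost everywhere. If $V^*$ is the transpose of $V$ and $\eta>0$, then $k$ integrations by parts give
\[
\int_{\rho>\eta}\Phi\,\overline g=\frac1{k!}\int_{\rho>\eta}(\rho-\eta)^k\,\big((V^*)^k\Phi\big)\,\overline g .
\]
Since $V$ has type $(1,0)$, we have $|(V^*)^k\Phi|\le C|\Phi|_k$. Let $\eta\to0$.
\end{proof}

\subsection{A converse estimate}
For $0<\eps\le1$ put
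\[
w=w_\eps=\min(1,\delta/\eps).
\]
If $f$ is holomorphic and $|f|_{k-1}\in L^2(\Omega)$, then $w|f|_k\in L^2(\Omega)$ by the Cauchy estimates. The next result recovers the norm of $w|f|_k$ from the pairing of $f$ with holomorphic functions, uniformly in $\eps$. The role of $\eps$ is that of the elliptic regularization in \cite{KN65}.

\begin{prop}\label{prop-converse}
Let $k\geq1$ and let $R>0$ be small enough. Let $\chi\in\mathcal C_0^\infty(B(p,R))$ be nonnegative and equal to $1$ on $B(p,R/2)$. There are $C>0$ and $0<\sigma\le R/4$, independent of $\eps$, with the following property. Suppose that $f\in\mathcal O(\Omega)$, that $|f|_{k-1}\in L^2(\Omega)$, and that
\begin{equation}\label{eq-hyp}
\Big|\int_{\Omega(R)}\chi f\,\overline g\Big|\le A\,\big\Vert\delta^kg/w\big\Vert_{\Omega(R)}
\end{equation}
for all bounded $g\in\mathcal O(\Omega(R))$. Then
\[
\big\Vert w|f|_k\big\Vert_{\Omega(3R)}\le C\Big(A+\big\Vert|f|_{k-1}\big\Vert_\Omega+\big\Vert w|f|_k\big\Vert_{\Omega(3R)\setminus\Omega(\sigma)}\Big).
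\]
\end{prop}

\begin{proof}
Put
\[
\mathcal N=\big\Vert w|f|_k\big\Vert_{\Omega(3R)},\qquad
\mathcal E=\big\Vert|f|_{k-1}\big\Vert_\Omega+\big\Vert\,|z-p|\,w|f|_k\big\Vert_{\Omega(3R)}.
\]
It suffices to prove $\mathcal N\le C(A+\mathcal E)$. The contribution of $\Omega(\sigma)$ to the last norm is at most $\sigma\mathcal N$, and can then be absorbed for small $\sigma$.

Consider the vectors $v$ for which all the numbers $\partial_vr_j(p)$ are real and positive. They form a cone containing an open subset of a maximally real subspace of $\cx^n$, so no nonzero holomorphic polynomial vanishes on them. Hence finitely many unit vectors $v$ in the cone can be chosen so that the $\partial_v^k$ span the holomorphic derivatives of order $k$. For small $R$, each of these satisfies
\begin{equation}\label{eq-cone}
z+xv\in\Omega,\quad\delta(z+xv)\ge cx\qquad\text{for } z\in\overline{\Omega(3R)},\ 0<x\le5R.
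\end{equation}
Fix one of them, and write $D=\partial_v$ and $a=D^{k-1}f$.

\smallskip
\emph{Step 1: regularization.} Let $K(x)=\theta(x)\eps^{-2}xe^{-x/\eps}$, where $\theta$ is smooth, equals $1$ near $0$, and vanishes for $x\ge R/2$. Then $|K|+\eps|K'|\le C\eps^{-1}e^{-x/2\eps}$. Define a holomorphic function on $\Omega(2R)$ by
\[
b(z)=\int_0^RK(x)\,a(z+xv)\,dx.
\]
We have $K(0)=0$ and $K'(0)=\eps^{-2}$. The function $K+2\eps K'+\eps^2K''$ vanishes near $0$, and is $O(\eps)$ together with its derivative. Integrating by parts in $x$, we get, with norms over $\Omega(2R)$,
\begin{equation}\label{eq-ode}
b-2\eps Db+\eps^2D^2b=a+e,\qquad
\norm b+\eps\norm{Db}+\eps^{-1}\norm e+\norm{De}\le C\mathcal E,
\end{equation}
and also
\[
|\nabla b(z)|+\eps|D^2b(z)|\le\frac C\eps\int_0^Re^{-x/2\eps}\,|\nabla a(z+xv)|\,dx.
\]
For a function $h$ on $(0,\infty)$,
\[
\Big\Vert\frac1\eps\int_0^\infty e^{-x/2\eps}|h(y+x)|\,dx\Big\Vert_{L^2(dy)}\le C\,\big\Vert\min(1,y/\eps)\,h\big\Vert_{L^2(dy)}.
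\]
This follows from Hardy's inequality for the part of $h$ on $(0,\eps)$, and from Young's inequality for the rest. We apply it on each real line parallel to $v$, measuring $y$ from the point where the line enters $\Omega(2R)$. By \eqref{eq-cone} we have $w\geq c\min(1,y/\eps)$ there, and also $|z-p|\le C|z+xv-p|$. Therefore, again over $\Omega(2R)$,
\begin{equation}\label{eq-hardy}
\norm{\nabla b}+\eps\norm{D^2b}\le C\mathcal N,\qquad\big\Vert\,|z-p|\,\nabla b\big\Vert\le C\mathcal E.
\end{equation}

\smallskip
\emph{Step 2: an upper bound.} Let $W=D+\sum_j(\overline{Dr_j}-Dr_j)L_j$. This is a $(1,0)$ vector field which equals $D$ at $p$, and $\overline D-W$ annihilates every $r_j$. Let $L=W-\overline D+\operatorname{div}W$. The divergence theorem gives
\begin{equation}\label{eq-parts}
\int_{\Omega}\Phi\,\overline{Dh}=\int_{\Omega}(L\Phi)\,\overline h
\end{equation}
when $\Phi$ and $h$ are smooth up to the boundary, $\Phi$ is supported in $\supp\chi$, and $h$ is holomorphic. Below we use such identities for functions whose relevant derivatives are only in $L^2$. This is justified by replacing each function $h$ by $h^\eta=h(\cdot+\eta v)$ and letting $\eta\downarrow0$.

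Take $g=D^{k+1}b^\eta$ in \eqref{eq-hyp}. Since $\delta/w\le\delta+\eps$, the Cauchy estimates and \eqref{eq-hardy} give, uniformly for small $\eta$,
\[
\big\Vert\delta^kg/w\big\Vert_{\Omega(R)}+\big\Vert\delta D^2b^\eta/w\big\Vert_{\Omega(R)}\le C\mathcal N.
\]
Applying \eqref{eq-parts} $k-1$ times, we obtain
\[
\int\chi f\,\overline g=\int(\chi a+\Psi)\,\overline{D^2b^\eta},\qquad \Psi=\sum_{|\beta|\le k-1}c_\beta\frac{\partial^\beta f}{\partial z^\beta}.
\]
Here the $c_\beta$ are smooth and supported in $\supp\chi$, and $c_\beta(p)=0$ when $|\beta|=k-1$. Thus $\Vert w|\Psi|_1\Vert\le C\mathcal E$. By Lemma~\ref{lem-bell} with exponent $1$, the term containing $\Psi$ is at most $C\mathcal E\mathcal N$. Letting $\eta\to0$ gives
\begin{equation}\label{eq-upper}
\Big|\int\chi a\,\overline{D^2b}\Big|\le C(A+\mathcal E)\mathcal N.
\end{equation}

\smallskip
\emph{Step 3: a lower bound.} We substitute \eqref{eq-ode} for $a$ in \eqref{eq-upper} and examine the terms. By \eqref{eq-parts}, \eqref{eq-ode} and \eqref{eq-hardy},
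\[
\int\chi b\,\overline{D^2b}=\int L(\chi b)\,\overline{Db}=\int\chi|Db|^2+O(\mathcal E\mathcal N).
\]
The real vector field $D+\overline D$ points into $\Omega$. Integrating along it, we find
\[
-2\eps\re\int\chi\,Db\,\overline{D^2b}=-\eps\int\chi\,(D+\overline D)|Db|^2\ge-C\eps\norm{Db}^2\ge-C\mathcal E\mathcal N.
\]
The term containing $e$ is also $O(\mathcal E\mathcal N)$, and the remaining term is $\eps^2\int\chi|D^2b|^2$. Consequently
\[
\int_{\Omega(R/2)}\big(|Db|^2+\eps^2|D^2b|^2\big)\le C(A+\mathcal E)\mathcal N.
\]
Now $D^kf=Db+\eps D(\eps D^2b-2Db)-De$, and $\eps w\le\delta$. The Cauchy estimates give
\[
\big\Vert wD^kf\big\Vert^2_{\Omega(R/4)}\le C(A+\mathcal E)\mathcal N+C\mathcal E^2.
\]
Sum over the chosen vectors $v$. The lower order derivatives, and the part of $\mathcal N$ coming from outside $\Omega(R/4)$, are bounded by $C\mathcal E$. Hence $\mathcal N^2\le C(A+\mathcal E)\mathcal N+C\mathcal E^2$. Since $\mathcal N$ is finite, the result follows.
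\end{proof}

\section{Smooth extension of proper maps}\label{sec-smooth}

\subsection{The products $uF^\alpha$}

\begin{prop}\label{prop-products}
Under the hypotheses of Theorem~\ref{thm-proper}, $uF^\alpha\in\mathcal C^\infty(\overline\Omega)$ for every multi-index $\alpha$.
\end{prop}

\begin{proof}
If $f\in\mathcal O(\Omega)$ and $\phi$ is a smooth function on $\cx^n$, then at each point of $\Omega$
\begin{equation}\label{eq-chain}
\big|f\cdot(\phi\circ F)\big|_k\le C\,\big(|\phi|_k\circ F\big)\sum_{|\alpha|\le k}|fF^\alpha|_k .
\end{equation}
Indeed, $\overline F$ is annihilated by the $\partial/\partial z_i$. So the left side at $z$ does not change if $\phi$ is replaced by the holomorphic part of its Taylor polynomial of degree $k$ at $F(z)$.

Let $m_k=\sum_{|\alpha|\le k}|uF^\alpha|_k$. By the Sobolev embedding theorem, it suffices to show that $m_k\in L^2(\Omega)$ for all $k$. This holds for $k=0$, since $\int|u|^2=\nu\operatorname{vol}(\Omega')$. Assume that $m_{k-1}\in L^2(\Omega)$. By \eqref{eq-chain}, $|u\cdot(h\circ F)|_{k-1}\in L^2(\Omega)$ for each entire function $h$. Hence $M_\eps=\norm{w_\eps m_k}_\Omega$ is finite. Suppose, for a contradiction, that $M_\eps\to\infty$ as $\eps\to0$.

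\smallskip
\emph{Step 1: a peak point.} Push the probability measure $M_\eps^{-2}w_\eps^2m_k^2\,dV$ forward by the map $z\mapsto(z,F(z))$. Along a sequence $\eps\to0$, these measures converge weakly to a probability measure $\mu$. The support of $\mu$ lies in the closure of the graph of $F$. It also lies in $\partial\Omega\times\partial\Omega'$, because $m_k$ is locally bounded and $F$ is proper.

Choose $(p,p')\in\supp\mu$ with $|p'|$ maximal. Then $p\in\cl(p')$, and the function $\ell(y)=\sum(y_i-p_i')\overline{p_i'}$ satisfies
\begin{equation}\label{eq-peak}
2\re\ell(y)\le-|y-p'|^2\qquad\text{for }(z,y)\in\supp\mu.
\end{equation}
Take $R$ so small that $p$ is the only point of $\cl(p')$ in the closed ball $\overline B(p,3R)$, and let $\chi,\sigma$ be as in Proposition~\ref{prop-converse}. There is a small neighborhood $U'$ of $p'$ such that $Y=\Omega'\cap U'$ is a Lipschitz domain and
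\begin{equation}\label{eq-local}
X:=\Omega(3R)\cap F^{-1}(U')\subset\Omega(\sigma).
\end{equation}
Then $F$ maps $X$ properly onto $Y$, and $\chi=1$ on $X$. Choose $\tau>0$ and $\chi'\in\mathcal C_0^\infty(U')$ with $\chi'=1$ on $B(p',2\tau)$.

For $t\ge1$ and $|\alpha|\le k$, put $h(y)=y^\alpha e^{t\ell(y)}$ and $f=f_\alpha=u\cdot(h\circ F)$. Let
\[
J_\eps(t)=\big\Vert w_\eps m_k\,e^{t\ell\circ F}\big\Vert_{\{|F-p'|\ge\tau\}}.
\]
In what follows $C$ is independent of $t$ and $\eps$, while $C_t$ is independent of $\eps$.

\smallskip
\emph{Step 2: verification of \eqref{eq-hyp}.} Let $g\in\mathcal O(\Omega(R))$ be bounded, and write
\begin{equation}\label{eq-split}
\int_{\Omega(R)}\chi f\,\overline g=\int_X(\chi'\circ F)f\,\overline g+\int_{\Omega(R)}\chi\,(1-\chi'\circ F)f\,\overline g.
\end{equation}
Apply \eqref{eq-chain} with $\phi=(1-\chi')h$, and then Lemma~\ref{lem-bell}. This bounds the last integral by $Ct^kJ_\eps(t)\Vert\delta^kg/w_\eps\Vert_{\Omega(R)}$.

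By a change of variables, the first integral on the right of \eqref{eq-split} equals
\[
\int_Y\chi'h\,\overline{g_*},\qquad\text{where}\quad g_*(y)=\sum_{z\in X,\ F(z)=y}\frac{g(z)}{u(z)}.
\]
The function $g_*$ is holomorphic off the set of critical values of $F$ and is square integrable. So it is holomorphic on $Y$. On $\Omega'\cap\supp\chi'$ we have $\delta'\le Cd_Y$. Lemma~\ref{lem-bell}, applied on $\Omega'$ with any exponent $j$, now bounds this integral by
\[
C_t\int_Yd_Y^{\,j}\,|g_*|\le C_t\int_X(d_Y\circ F)^j\,|g|\,|u|\le C_t\sup_X\,(d_Y\circ F)^j|g|.
\]
Let $D=\Omega(R)$ and $s=k+n$. The mean value inequality gives $|g|\le Cd_D^{-s}\Vert\delta^kg\Vert_D$. By \eqref{eq-cone} and \eqref{eq-local}, the whole of $X$ has an $a$-direction in $D$ for some $a>0$. So Proposition~\ref{prop-hopf} applies with $\pi=F$ and $\Phi$ the inclusion of $X$ in $D$. It shows that for $j=Ns$ the supremum above is at most $C\Vert\delta^kg\Vert_D$. Since $w_\eps\le1$, we have proved \eqref{eq-hyp} with
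\[
A=C_t+Ct^kJ_\eps(t).
\]

\smallskip
\emph{Step 3: the contradiction.} By \eqref{eq-local}, $|F-p'|\ge\tau$ on $\Omega(3R)\setminus\Omega(\sigma)$. By \eqref{eq-chain}, the norm of $w_\eps|f_\alpha|_k$ over this set is therefore at most $Ct^kJ_\eps(t)$. Proposition~\ref{prop-converse} yields
\[
\big\Vert w_\eps|f_\alpha|_k\big\Vert_{\Omega(3R)}\le C_t+Ct^kJ_\eps(t),\qquad|\alpha|\le k.
\]
Apply \eqref{eq-chain} once more, to the function $ue^{t\ell\circ F}$ and to $\phi=y^\beta e^{-t\ell}$ with $|\beta|\le k$. This gives $m_k|e^{t\ell\circ F}|\le Ct^k\sum_{|\alpha|\le k}|f_\alpha|_k$. Hence
\[
\big\Vert w_\eps m_k\,e^{t\ell\circ F}\big\Vert_{\Omega(3R)}\le C_t+Ct^{2k}J_\eps(t).
\]
Divide by $M_\eps$, square, and let $\eps\to0$ with $t$ fixed. The term $C_t$ disappears. By weak convergence and \eqref{eq-peak},
\[
\int_{\{|z-p|<3R\}}e^{2t\re\ell(y)}\,d\mu\le Ct^{4k}\int_{\{|y-p'|\ge\tau\}}e^{2t\re\ell(y)}\,d\mu\le Ct^{4k}e^{-t\tau^2}.
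\]
On the other hand, $2\re\ell>-\tau^2/2$ on a neighborhood of $(p,p')$, and this neighborhood has positive $\mu$-measure. So the left side is at least $ce^{-t\tau^2/2}$. This is impossible for large $t$. Thus $M_\eps$ is bounded, and $m_k\in L^2(\Omega)$ by monotone convergence.
\end{proof}

\subsection{Division by the Jacobian}
The next lemma is the division theorem of \cite{BC82,DF82}. We give a proof that applies at corners.

\begin{lem}\label{lem-division}
Let $u,f\in\mathcal O(\Omega)$, with $f$ bounded and $uf^j\in\mathcal C^\infty(\overline\Omega)$ for all $j\geq0$. If $u$ does not vanish to infinite order at $p\in\partial\Omega$, then all derivatives of $f$ are bounded near $p$.
\end{lem}

\begin{proof}
Let $q$ be the order of vanishing of $u$ at $p$. The Taylor series of $u$ at $p$ is holomorphic, so $\partial_v^qu(p)\ne0$ for an open set of unit vectors $v$. We show that $|\partial_v^Nf|\le C_N/\delta$ near $p$ for each such $v$ and each $N\geq1$. Then every derivative of $f$ is $O(1/\delta)$, and integrating twice along an inward direction proves the lemma.

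Fix $z$ close to $p$ and let $d=\delta(z)$. Put
\[
\lambda=d^{N+2},\quad r=d^{1/(2N)},\quad K=q(N+2)+1,\quad j=2K.
\]
Fix an integer $M\geq 2NKj$. Let $P_i(\zeta)$ be the Taylor polynomial of degree $M-1$ at $0$ of $(uf^i)(z+\zeta v)$, and let $Q=P_1/P_0$. The coefficients of $P_0,P_1,P_j$ are bounded independently of $z$. Since $u^{j-1}(uf^j)=(uf)^j$, we have $P_0^{j-1}P_j-P_1^j=O(|\zeta|^M)$ for $|\zeta|\le1$. Let $E=\{|\zeta|\le r:|P_0(\zeta)|<d^K\}$. For $|\zeta|\le r$ and $\zeta\notin E$, it follows that
\[
|Q|^j\le C|P_0|^{-1}+Cr^M|P_0|^{-j}\le Cd^{-K},\qquad\text{so that}\qquad|Q|\le Cd^{-1/2}.
\]

On $|\zeta|\le r$ the derivative $P_0^{(q)}$ is close to $\partial_v^qu(p)$. So every divided difference of $P_0$ of order $q$ there is bounded away from zero. If $E$ contained $q+1$ points at mutual distances at least $\lambda$, the corresponding divided difference would be $O(d^K\lambda^{-q})=O(d)$. Hence $E$ is covered by at most $q$ open discs of radius $\lambda$.

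Choose circles $|\zeta|=d_1\in[d/4,d/2]$ and $|\zeta|=r_1\in[r/2,r]$ which miss the closures of these discs. On the first circle, $f(z+\zeta v)=Q(\zeta)+O(d^{M-K})$. Insert this in Cauchy's formula for $\partial_v^Nf(z)$. Then move the contour for $Q$ out to the second circle, picking up arcs of total length $O(\lambda)$ around the discs in between. We obtain
\[
|\partial_v^Nf(z)|\le Cd^{M-K-N}+Cd^{-1/2}\big(r^{-N}+\lambda d^{-N-1}\big)\le C/d.\qedhere
\]
\end{proof}

\subsection{Proof of Theorems~\ref{thm-proper} and~\ref{thm-bihol}}
By Proposition~\ref{prop-products}, $uF_i^j\in\mathcal C^\infty(\overline\Omega)$ for each component $F_i$ and each $j\geq0$. Proposition~\ref{prop-jacobian}, applied along an inward segment, shows that $u$ does not vanish to infinite order at any boundary point. Lemma~\ref{lem-division} now proves Theorem~\ref{thm-proper}.

For Theorem~\ref{thm-bihol}, we may assume by symmetry that $F^{-1}$ extends continuously. Then each $\cl(p')$ is a single point, so $F\in\mathcal C^\infty(\overline\Omega)$. In particular $F$ extends continuously, and the same argument gives $F^{-1}\in\mathcal C^\infty(\overline{\Omega'})$. The two extensions are inverse to each other. \qed

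\begin{proof}[Proof of Corollary~\ref{cor-cr}]
Let $\Omega,\Omega'$ be the bounded domains enclosed by $M,M'$. By the Bochner-Hartogs theorem for continuous CR functions \cite{Wei69,Wei70}, the given map extends to a map $F$ which is continuous on $\overline\Omega$ and holomorphic on $\Omega$.

For $y\notin M'$, the fiber $F^{-1}(y)$ is a compact analytic set, hence finite. Its cardinality with multiplicity is the winding number of $F|_M$ about $y$. This number is $0$ outside $\overline{\Omega'}$. It is $\pm1$, hence $1$, in $\Omega'$.

For $y\in M'$, the analytic set $F^{-1}(y)\cap\Omega$ has at most one limit point on $M$, so it is discrete by the maximum principle. If it were nonempty, $F$ would be open near one of its points and would take values outside $\overline{\Omega'}$. Thus $F:\Omega\to\Omega'$ is biholomorphic, and Theorem~\ref{thm-bihol} applies.
\end{proof}

\subsection{Proof of Theorem~\ref{thm-example}}
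Let $P$ be a convex open subset of the strip $\{|\im\zeta|<\pi/2\}$ which has smooth boundary, is bounded on the right, and coincides with the strip where $\re\zeta<0$. Then $\exp P$ is a smoothly bounded domain, and it coincides with the right half-plane inside the unit disc. Use coordinates $(z_1,z_2)$, write $x=\log|z_1|^2$, and set
\[
\Omega=\{|x|<\pi/2,\ \ z_2e^{-ix}\in\exp P\}.
\]
The corners are generic, since the first condition does not involve $z_2$ and the second has a defining function with nonzero $z_2$-derivative. Where $z_2\ne0$, the domain is locally convex in the coordinates $(\log z_1,\log z_2)$. Where $|z_2|<1$, it is locally given by $|x|<\pi/2$ and $\re(z_2z_1^{-2i})>0$. So $\Omega$ is pseudoconvex.

On $\overline\Omega\setminus\{z_2=0\}$ there is a continuous branch of $\log z_2$ whose imaginary part $\theta$ satisfies $|\theta-x|\le\pi/2$. Define
\[
F(z_1,z_2)=\big(z_1e^{(i/2)\log z_2},\,z_2\big).
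\]
At the image point, the value of $x$ is $x'=x-\theta$. Since $|\theta+x'|\le\pi/2$, the image point determines $\theta$. Thus $F$ is injective on $\overline\Omega\setminus\{z_2=0\}$, and it extends biholomorphically to a neighborhood of each point of this set. As $F$ preserves $z_2$, the bounded pseudoconvex domain $\Omega'=F(\Omega)$ has generic corners where $z_2\neq0$.

Where $|z_2|<1$, the domain $\Omega$ is given by $|x|<\pi/2$ and $|\theta-x|<\pi/2$. Hence $\Omega'$ is given there by $|\theta+x'|<\pi/2$ and $|x'|<\pi/2$, that is, by
\[
\re(z_2e^{ix'})>0,\qquad|x'|<\pi/2.
\]
So $\Omega'$ has generic corners along $z_2=0$ as well. Finally, $F(1,t)=(e^{(i/2)\log t},t)$ has no limit as $t\downarrow0$. \qed

\section{Faces of finite type}

\subsection{Analytic discs near the boundary}
Let $\Delta$ be the unit disc. All discs in this section take their values in one fixed ball containing $\overline\Omega$. We use D'Angelo's theorem \cite{DA82} that the points of finite type form an open subset of any smooth real hypersurface.

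\begin{lem}\label{lem-disc}
Let $K$ be a compact set of points of finite type in a smooth real hypersurface. There are $C,\kappa>0$ such that, for $0<d\le1$, every holomorphic disc $\gamma$ with $\dist(\gamma,K)\le d$ on $\Delta$ satisfies $|\gamma'(0)|\le Cd^\kappa$.
\end{lem}

\begin{proof}
Otherwise there are discs $\gamma_j$, within distance $d_j$ of $K$, with $|\gamma_j'(0)|\ge j\lambda_j$, where $\lambda_j=d_j^{1/j}$. Then $\lambda_j\to0$, and we may assume that $\gamma_j(0)\to p\in K$. Let $r\in\mathcal C^\infty(\cx^n)$ define the hypersurface near $K$. We have $r\circ\gamma_j=O(d_j)$, and the derivatives of $r\circ\gamma_j$ are locally uniformly bounded. By interpolation, its derivatives of any fixed order are $O(d_j^{1/2})$ on $\frac12\Delta$.

Choose a linear form $\ell_j$ of norm one with $|\ell_j(\gamma_j'(0))|\ge\lambda_j$. Then $\ell_j\circ\gamma_j$ is injective on a disc $|\zeta|<c\lambda_j$, and the image contains a disc of radius $4\sigma_j$, where $\sigma_j=c'\lambda_j^2$. So there is a point $q_j$ on $\gamma_j$, with $|q_j-\gamma_j(0)|=O(\lambda_j)$ and $|q_j-p|\ge2\sigma_j$, such that $\pi_j=(\ell_j\circ\gamma_j)^{-1}\circ\ell_j$ is defined on $B(q_j,2\sigma_j)$. Let $\theta$ be a cutoff function supported in the unit ball and equal to $1$ near $0$, and put
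\[
e_j(z)=\theta\big((z-q_j)/\sigma_j\big)\;r\big(\gamma_j(\pi_j(z))\big).
\]
For each $k$ we have $\norm{e_j}_{\mathcal C^k}\le C_k\lambda_j^{j/2-2k}\to0$. After passing to a subsequence, the $e_j$ have disjoint supports. Then $\sum e_j$ is smooth and vanishes to infinite order at $p$. The hypersurface $\{r=\sum e_j\}$ therefore has finite type at $p$. But it contains a germ of $\gamma_j$ at each $q_j$, and $q_j\to p$. This contradicts D'Angelo's theorem.
\end{proof}

A \emph{$\nu$-valued disc} is a continuous map $\gamma$ from $\Delta$ to the $\nu$-th symmetric power of $\cx^n$ which, off a discrete set, is locally given by $\nu$ holomorphic maps $\gamma_1,\dots,\gamma_\nu$. For $|\zeta|,|\zeta_0|\le1/2$, each point $x$ of $\gamma(\zeta)$ satisfies
\begin{equation}\label{eq-roots}
\dist(x,\gamma(\zeta_0))\le C|\zeta-\zeta_0|^{1/\nu}.
\end{equation}
To see this, apply the Cauchy estimates to $\prod_i\ell(\gamma_i-x)$, which vanishes at $\zeta$, with $\ell$ chosen by \eqref{eq-linear} for the vectors $\gamma_i(\zeta_0)-x$.

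\begin{lem}\label{lem-multi}
Let $K_1,\dots,K_m$ be as in Lemma~\ref{lem-disc} and let $\nu\geq1$. There is $\kappa>0$ with the following property. If all values of a $\nu$-valued disc lie within distance $d\le1$ of $\bigcup K_i$, then for each holomorphic polynomial $h$ the function $g=\sum_ih\circ\gamma_i$ satisfies $|g'(0)|\le C_hd^\kappa$.
\end{lem}

\begin{proof}
We use induction, first on $m$ with $\nu=1$, and then on $\nu$. The case $\nu=m=1$ is Lemma~\ref{lem-disc}. Let $\kappa\le1$ be an exponent valid in all earlier cases. We may assume that $d$ is small. Put $\beta=\kappa/(2\nu)$ and $\sigma=d^{\beta\kappa/2}$. Let $q(\zeta)$ be $\dist(\gamma(\zeta),K_m)$ if $\nu=1$, and the diameter of $\gamma(\zeta)$ if $\nu>1$.

Suppose first that $q\le d^\beta$ on $\sigma\Delta$. The barycenter $b$ of $\gamma$ is an ordinary holomorphic disc. On $\sigma\Delta$ it stays within $2d^\beta$ of $K_m$ if $\nu=1$, and of $\bigcup K_i$ if $\nu>1$. An earlier case gives $\sigma|b'(0)|\le Cd^{\beta\kappa}$. Since $g-\nu\,h\circ b=O(d^\beta)$ on $\sigma\Delta$, we get $|g'(0)|\le C\sigma$.

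Otherwise $q(\zeta_0)>d^\beta$ for some $\zeta_0\in\sigma\Delta$. Apply \eqref{eq-roots} on the disc of radius $cd^{\beta\nu}=cd^{\kappa/2}$ about $\zeta_0$. If $\nu=1$, then $\gamma$ stays there at distance more than $d$ from $K_m$. If $\nu>1$, then $\gamma$ splits there into two multivalued discs, each with fewer values. The earlier cases give $|g'(\zeta_0)|\le Cd^{\kappa/2}$. As $g''$ is bounded on $\frac12\Delta$, we again have $|g'(0)|\le C\sigma$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm-finite}}
The boundary $\partial\Omega$ is a finite union of sets $K_i$ as above. Let $F:\Omega\to\Omega'$ be proper, let $h$ be a holomorphic polynomial, and put $g(y)=\sum_{F(x)=y}h(x)$. We claim that, for some $\kappa_1>0$,
\begin{equation}\label{eq-holder}
|\nabla g(y)|\le C\,\delta'(y)^{\kappa_1-1}.
\end{equation}
We may assume that $y$ is not a critical value of $F$ and that $d=\delta'(y)$ is small. Let $N$ be the exponent of Corollary~\ref{cor-pullback} for the map $F$, and let $\eta=1/(4N)$.

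Suppose that some $x\in F^{-1}(B(y,d/2))$ has $\delta(x)\ge d^\eta$. The radius of growth of the bounded function $g$ at $F(x)$ is then at least $cd^{1/4}$. By \eqref{eq-shift} the same holds at $y$, with a smaller constant. Hence $|\nabla g(y)|\le Cd^{-1/2}$.

Otherwise, for each unit vector $v$, the $\nu$-valued disc $\zeta\mapsto F^{-1}(y+\zeta dv/2)$ stays within $d^\eta$ of $\partial\Omega$. Lemma~\ref{lem-multi} gives $d|\partial_vg(y)|\le Cd^{\eta\kappa}$. This proves \eqref{eq-holder}.

Since $\Omega'$ is Lipschitz, \eqref{eq-holder} implies that $g$ extends continuously to $\overline{\Omega'}$. Sums of polynomials over unordered $\nu$-tuples separate such tuples. Therefore $F^{-1}(y)$ converges as $y\to p'\in\partial\Omega'$, and $\cl(p')$ has at most $\nu$ points. Theorem~\ref{thm-proper} completes the proof. \qed

\section{Boundary currents on domains with generic corners}\label{sec-currents}

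\subsection{Distributions supported on the boundary}

\begin{lem}\label{lem-support}
Let $S$ be a distribution supported in $\partial\Omega$. If $\dbar S$ annihilates the forms described in \textup{(b)} of Theorem~\ref{thm-currents}, then $S=0$.
\end{lem}

\begin{proof}
Work in coordinates near a boundary point, with $r_j$ and $L_j$ as in Section~\ref{sec-pairing}. For a test function $\phi$, consider the $(n,n-1)$-form $r_j\phi\,(\overline L_j\lrcorner\,dV)$. Its pullback to $\{r_j=0\}$ vanishes because of the factor $r_j$. Its pullback to every other face vanishes because $\overline L_j$ is tangent to that face. The hypothesis thus gives $r_j\overline L_jS=0$ for each $j$.

Locally $S$ has finite order and is supported in $\{r_1\cdots r_m=0\}$. So $r^aS=0$ for some monomial $r^a=r_1^{a_1}\cdots r_m^{a_m}$. If $a_j>0$, then applying $\overline L_j$ gives
\[
0=a_j(r^a/r_j)S+r^a\overline L_jS=a_j(r^a/r_j)S.
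\]
The exponents can therefore be lowered one at a time, until we reach $S=0$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm-currents}}
We use three results of \cite{CS15}. A holomorphic function on $\Omega$ which extends to a distribution on $\Mm$ lies in $\Ai(\Omega)$ (Proposition~2.1). Each $f\in\Ai(\Omega)$ has a distributional extension $\ce f$, supported in $\overline\Omega$, with $\bc f=-\dbar(\ce f)$ (Theorem~2.4 and the proof of Theorem~1.1). The current $\bc f$ annihilates the forms in (a) (Proposition~2.5). By \eqref{eq-bc} and a partition of unity, $\bc f$ also annihilates the forms in (b). This proves necessity.

Conversely, let $\gamma$ annihilate both classes of forms. By (b), it is supported in $\partial\Omega$. We first solve a $\dbar$-equation as in the smooth case treated in \cite{CS15}. Delete one point from each of the finitely many relatively compact components of $\Mm\setminus\overline\Omega$. The resulting manifold is connected and noncompact. By Malgrange's theorem \cite{Mal57}, $\dbar$ maps its smooth $(n,n-1)$-forms onto its smooth $(n,n)$-forms. By (a), $\gamma$ annihilates the kernel of this map. So, by duality, $\gamma=-\dbar\Lambda$ for a compactly supported distribution $\Lambda$ on this manifold.

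The distribution $\Lambda$ is holomorphic off $\partial\Omega$. It vanishes outside $\overline\Omega$ by analytic continuation, since no component of the exterior is now relatively compact. Thus $f=\Lambda|_\Omega$ lies in $\Ai(\Omega)$. The distribution $S=\Lambda-\ce f$ is supported in $\partial\Omega$, and $\dbar S=\bc f-\gamma$ annihilates the forms in (b). By Lemma~\ref{lem-support}, $S=0$, and hence $\gamma=\bc f$. \qed

\end{document}
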